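\documentclass[12pt]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator*{\Lim}{Lim}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\title[Periodic decompositions in Euclidean space]{A Periodic Decomposition Theorem in Euclidean Space and Periodicity of Delone Sets with $N_\Lambda(T)<\kappa T^2$}
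\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The algebraic approach to Nivat's conjecture rests on a theorem of Kari and Szabados: a lattice configuration of low complexity is a finite sum of periodic configurations. We prove a decomposition theorem for point sets in $\R^d$, assuming neither an underlying lattice nor finite local complexity. An integer-weighted set of bounded density is a finite sum of periodic measures if and only if it tiles with a non-zero compactly supported function, and if and only if its Fourier transform has gaps of a fixed size with positive density. In particular, every translational tiling of $\R^d$ by a bounded measurable set is a finite sum of periodic measures whose periods depend only on the tile. We also settle the Period Conjecture of Lagarias and Pleasants, the counterpart of Nivat's conjecture for Delone sets. A Delone set in $\R^d$ with fewer than $\kappa T^2$ patches of radius $T$, for a single $T$, has $d-1$ independent periods. The cases of the conjecture with higher exponents are false. In their place we obtain a periodic decomposition, under a bound of order $T^d$ whose constant is optimal.
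\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Background and motivation}

For a map $\eta$ from $\Z^2$ to a finite alphabet, let $P_\eta(k,n)$ be the number of its $k\times n$ patterns. Call a function \emph{periodic} if at least one non-zero translation leaves it invariant. Nivat's conjecture states that $\eta$ is periodic as soon as $P_\eta(k,n)\le kn$ for some $k,n$. The methods developed for it have shown that several local constraints force periodic structure on a lattice. This paper asks whether the same constraints do so for point sets in $\R^d$.

A set $\Lambda\subset\R^d$ is a \emph{Delone set with constants $(r,R)$} if its points are at least $r$ apart and every closed ball of radius $R$ meets it. Let $N_\Lambda(T)$ be the number of distinct patches $(\Lambda-x)\cap B_T$ with $x\in\Lambda$, where $B_T$ is the closed ball of radius $T$ about the origin. The Euclidean counterpart of Nivat's conjecture is the Period Conjecture of \cite{LP}.

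\begin{conjecture}[Lagarias and Pleasants, 2002]\label{conj:LP}
For $1\le j\le d$ there is $c_j=c_j(d,r,R)>0$ such that every Delone set $\Lambda\subset\R^d$ with constants $(r,R)$ and $N_\Lambda(T)<c_jT^{d-j+1}$ for all large $T$ has $j$ linearly independent periods.
\end{conjecture}

\noindent We first review the work on which we build.

\medskip\noindent\textit{Complexity on the lattice.}
Periodicity was deduced from $P_\eta(k,n)\le kn/144$ by Epifanio, Koskas and Mignosi \cite{EKM}, from $kn/16$ by Quas and Zamboni \cite{QZ}, and from $kn/2$ by Cyr and Kra \cite{CK15}. Kari and Szabados \cite{KS} showed that a configuration of low complexity has an \emph{annihilator}, that is, a linear relation among finitely many of its translates. They also showed that an annihilator yields a decomposition into periodic configurations. Colle and Garibaldi \cite{CG} used such decompositions to prove Nivat's conjecture for $k\le4$, extending \cite{CK16}.

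\medskip\noindent\textit{Complexity of Delone sets.}
Lagarias and Pleasants \cite{LP} proved the case $j=d$ of their conjecture. Aperiodic examples of unexpectedly low complexity in dimension $d\ge3$ go back to Cassaigne \cite{Cas}. For repetitive sets, orders of growth can be compared with those of lattice configurations \cite{Jul}, with constants that depend on the set. Herva and Kari \cite{HK} extended the step from annihilators to decompositions to functions on $\R^d$. They also found annihilators for Meyer sets of slowly growing complexity.

\medskip\noindent\textit{Translational tilings.}
A function $f$ \emph{tiles} with $\Lambda$ if $\sum_{\lambda\in\Lambda}f(\cdot-\lambda)$ is constant almost everywhere. In $\Z^d$ a finite tile supplies an annihilator directly, and the resulting decomposition underlies the work of Bhattacharya \cite{Bha} and of Greenfeld and Tao \cite{GT}. On the real line, Leptin and M\"uller \cite{LM} and Kolountzakis and Lagarias \cite{KLa} proved that a set of bounded density which tiles with a non-zero compactly supported function is a finite union of arithmetic progressions. For $d\ge2$, the published structure theorems known to us concern special tiles, such as those whose Fourier transform has a discrete zero set \cite{Kol}, or rational or axis-parallel polygonal sets \cite{DGGM1,DGGM2}. Greenfeld \cite{Gre} names the absence of a continuous dilation lemma as an obstacle. A general theorem has to allow for tiles with no fully periodic tiling, which exist already in $\R^3$ \cite{OAI}.

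\medskip\noindent\textit{Spectral gaps.}
A classical theorem of Szeg\H{o} implies that a finite-valued sequence whose Fourier transform vanishes on an arc is periodic; see \cite{BSW}. There are related rationality theorems for power series in several variables \cite{Str}. Off the lattice, one gap is not enough, even for small perturbations of $\Z$ \cite{KLe}.

\subsection{Main results}

A function $\eta\colon\R^d\to\R$ has \emph{bounded density} if
\[
\|\eta\|:=\sup_{x\in\R^d}\ \sum_{y\in x+[0,1]^d}|\eta(y)|<\infty .
\]
We identify it with the measure $\sum_y\eta(y)\delta_y$. Its \emph{spectrum} is the support of the Fourier transform of this measure. A \emph{configuration} is an integer-valued function of bounded density. An \emph{annihilator} of $\eta$ is a non-zero finitely supported function $\nu\colon\R^d\to\Z$ with $\nu*\eta=0$.

A closed set $\Sigma\subset\R^d$ is \emph{lacunary} if there are $\delta,\rho>0$ and arbitrarily large balls in which the points $\xi$ with $\dist(\xi,\Sigma)\ge\delta$ occupy a proportion at least $\rho$ of the volume.

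Our first result is a structure theorem.

\begin{theorem}[Periodic decomposition in $\R^d$]\label{thm:decomp}
For a configuration $\eta\colon\R^d\to\Z$ the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $f*\eta$ is constant almost everywhere, for some non-zero compactly supported $f\in L^1(\R^d)$;
\item the spectrum of $\eta$ is lacunary;
\item $\eta$ has an annihilator;
\item $\eta=\eta_1+\cdots+\eta_m$, where each $\eta_i\colon\R^d\to\R$ has bounded density and a period $h_i\neq0$.
\end{enumerate}
The annihilator and the periods can be chosen to depend only on an upper bound for $\|\eta\|$ and on $f$. They can also be chosen to depend only on that bound and on a lacunary set containing the spectrum.
\end{theorem}

The new implications are (i)$\Rightarrow$(iii) and (ii)$\Rightarrow$(iii). Compact support cannot be dropped from (i) \cite{KLe}, and bounded density cannot be dropped either \cite{Tse}. The theorem has the following consequences for tilings and for lattice configurations.

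\begin{corollary}\label{cor:tiling}
Let $\Omega\subset\R^d$ be a bounded measurable set of positive measure and let $w\in\mathbb N$. There are non-zero vectors $h_1,\dots,h_m$ with the following property. Whenever the translates $\Omega+\lambda$, $\lambda\in\Lambda$, cover almost every point exactly $w$ times, we have $1_\Lambda=\eta_1+\cdots+\eta_m$, with $\eta_i$ of bounded density and $h_i$-periodic. In particular, the spectrum of every such tiling lies in $\bigcup_i\{\xi:\xi\cdot h_i\in\Z\}$.
\end{corollary}

\begin{corollary}\label{cor:szego}
If the Fourier transform of a bounded function $\eta\colon\Z^d\to\Z$ vanishes on a non-empty open subset of the torus, then $\eta$ has an annihilator supported in $\Z^d$ and is a finite sum of periodic functions.
\end{corollary}

The proof of Theorem~\ref{thm:decomp} has two parts.
\begin{enumerate}
\item From (i) or (ii) we construct a square-summable function $\psi$, of bounded but possibly infinite support, for which $\psi*\eta$ is zero or very small. Under (i) this comes from a dimension count, and under (ii) from averaging characters over the gaps.
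\item We replace $\psi$ by a true annihilator, using the fact that a non-singular integer matrix with short rows cannot have many tiny singular values. This use of determinants is modelled on L\"uck's proof of his approximation theorem \cite{Luck}.
\end{enumerate}

Our second result concerns complexity, and allows the points to be coloured. If the support of a configuration $\eta$ is a Delone set $\Lambda$, let $N_\eta(T)$ be the number of distinct functions $\eta(x+\cdot)|_{B_T}$ with $x\in\Lambda$.

\begin{theorem}\label{thm:main}
Let $d\ge2$, and let $\eta$ be a configuration whose support is a Delone set with constants $(r,R)$. Let $v$ be the supremum of the volumes of its Voronoi cells.
\begin{enumerate}[label=(\alph*)]
\item If $N_\eta(T)<\vol(B_{T-R})/v$ for some $T\ge2R$, then $\eta$ satisfies the four conditions of Theorem~\ref{thm:decomp}.
\item If $N_\eta(T)<\kappa T^2$ for some $T>0$, where
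\[
\kappa=\frac{r^{d-2}}{25(d+1)^2(8R)^d},
\]
then $\eta$ has $d-1$ linearly independent periods.
\end{enumerate}
\end{theorem}

Together with the case $j=d$ from \cite{LP} and the example in Proposition~\ref{prop:example}, part (b) decides every case of the Period Conjecture.

\begin{corollary}\label{cor:LP}
Conjecture~\ref{conj:LP} holds if and only if $j\ge d-1$. In particular, it holds in the plane.
\end{corollary}

Part (a) is the statement that survives in the other cases. Its constant is optimal. Indeed, $\eta=1_{\Z^d}+1_{\{0\}}$ has $v=1$ and $N_\eta(T)\sim\vol(B_T)$. It has no annihilator, because $\nu*\eta$ is the sum of $\nu$ and a $\Z^d$-periodic function.

Section~\ref{sec:prelim} fixes notation, recalls how an annihilator gives a decomposition, and introduces the class of functions $\psi$ that we use. Section~\ref{sec:decomp} proves Theorem~\ref{thm:decomp} and its corollaries. Section~\ref{sec:main} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:LP}.

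\section{Preliminaries}\label{sec:prelim}

\subsection{Configurations and counting}

Write $Q_L=[-L,L]^d$, $B(z,s)=z+B_s$ and $e(t)=e^{2\pi it}$. Fourier transforms are taken against $e(-\xi\cdot y)$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to \emph{counting} measure on $\R^d$. We fix a Banach limit $\Lim$, that is, a positive shift-invariant linear extension of the limit to bounded sequences.

If $\eta$ is a configuration with $\|\eta\|\le D$ and $L\in\mathbb N$, then
\begin{equation}\label{eq:mass}
\sum_{y\in x+Q_L}|\eta(y)|\le(2L)^dD\qquad(x\in\R^d).
\end{equation}
Hence $(\psi*\eta)(x)=\sum_y\psi(x-y)\eta(y)$ is a finite sum for every function $\psi$ of bounded support. Likewise, for $f\in L^1$ of compact support, $f*\eta=\sum_y\eta(y)f(\cdot-y)$ is a locally finite sum.

Two counting facts will be used repeatedly. First, for every finite $S\subset\R^d$ and $\varepsilon>0$ there is a finite non-empty $F\subset\R^d$ with
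\begin{equation}\label{eq:folner}
|F+S|\le(1+\varepsilon)|F|.
\end{equation}
One takes a large box in the free abelian group generated by $S$. Second, for finite $F$ and measurable $E$,
\begin{equation}\label{eq:average}
\int_{\R^d}|(F+t)\cap E|\,dt=|F|\vol(E).
\end{equation}

\subsection{Annihilators and periodic decompositions}

The next lemma is essentially known. Its proof combines the dilation argument of \cite{KS} with the averaging argument of \cite{GT}; compare \cite{HK}. We include it because we need components of bounded density and periods that do not depend on $\eta$.

\begin{lemma}\label{lem:dilation}
Let $D\in\mathbb N$, and let $\nu$ be an annihilator of a configuration $\eta$ with $\|\eta\|\le D$. Translate $\nu$ so that $\nu(0)\ne0$, and put $q=(D\|\nu\|_1)!$. Then $\eta=\sum_{a\in\supp\nu\setminus\{0\}}\eta_a$, where $\eta_a$ has bounded density and period $qa$.
\end{lemma}

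\begin{proof}
Put $\nu_n=\sum_a\nu(a)\delta_{na}$. For a prime $p$, the $p$th convolution power of $\nu$ is congruent to $\nu_p$ modulo $p$. Hence $\nu_p*\eta\equiv0\pmod p$. Since $|\nu_p*\eta|\le D\|\nu\|_1$, we get $\nu_p*\eta=0$ when $p>D\|\nu\|_1$. As $\|\nu_p\|_1=\|\nu\|_1$, the argument can be repeated. It gives $\nu_{1+jq}*\eta=0$ for every $j\ge0$, because all prime factors of $1+jq$ exceed $D\|\nu\|_1$.

Applying $\Lim_j$ to this identity yields the decomposition, with
\[
\eta_a(x)=-\frac{\nu(a)}{\nu(0)}\,\Lim_j\,\eta\bigl(x-(1+jq)a\bigr).
\]
Shift-invariance of $\Lim$ shows that $qa$ is a period of $\eta_a$. Positivity of $\Lim$, applied to finite subsets of a unit cube, shows that $\|\eta_a\|\le|\nu(a)|D$.
\end{proof}

\subsection{Kernels}

\begin{definition}
A function $\psi\colon\R^d\to\C$ is a \emph{kernel} if, for every finite $A\subset\R^d$, the matrix $(\psi(a-b))_{a,b\in A}$ is Hermitian with all eigenvalues in $[0,1]$.
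\end{definition}

No continuity is required. A pointwise limit of kernels is clearly a kernel.

\begin{lemma}\label{lem:kernel}
Let $\psi$ be a kernel.
\begin{enumerate}[label=(\roman*)]
\item $\|\psi\|_2^2\le\psi(0)\le1$.
\item If $\phi$ is positive definite and $\phi(0)=1$, then $\phi\psi$ is a kernel.
\item $\psi$ is a limit in $\|\cdot\|_2$ of finitely supported kernels $\psi'$ with $\psi'(0)=\psi(0)$ and $\supp\psi'\subset\supp\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G=(\psi(a-b))_{a,b\in A}$, with $0\in A$. Comparing the $(0,0)$ entries in $G^2\le G\le I$ gives (i). The Schur product theorem, applied to $G$ and to $I-G$, gives (ii).

For (iii), choose a finite $S\ni0$ with $\sum_{h\notin S}|\psi(h)|^2\le\varepsilon$, and $F$ as in \eqref{eq:folner}. The function $\phi(h)=|F\cap(F+h)|/|F|$ is positive definite and finitely supported. It takes values in $[0,1]$, equals $1$ at $0$, and is at least $1-\varepsilon$ on $S$. Thus $\|\psi-\phi\psi\|_2^2\le\varepsilon^2+\varepsilon$.
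\end{proof}

\section{Proof of the periodic decomposition theorem}\label{sec:decomp}

Throughout this section $D$ is a positive integer and $\cX$ is a family of configurations with $\|\eta\|\le D$ for all $\eta\in\cX$. Treating a whole family at once gives the uniformity asserted in Theorem~\ref{thm:decomp}.

The central step turns an approximate relation with complex coefficients into an exact relation with integer coefficients. The threshold in it depends only polynomially on $L$.

\begin{proposition}\label{prop:key}
Let $L\in\mathbb N$, $0<\rho\le1$ and $\beta=(4L)^dD$. Suppose that $\psi$ is a kernel supported in $Q_L$, with $\psi(0)\ge\rho$, such that
\begin{equation}\label{eq:key}
\sup_{\eta\in\cX}\ \sup_{x\in\R^d}\ \bigl\|(\psi*\eta)1_{x+Q_L}\bigr\|_2<\frac\rho2\,(2\beta^2)^{-2^{d+1}/\rho}.
\end{equation}
Then the members of $\cX$ have a common annihilator.
\end{proposition}

\begin{proof}
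\textit{Step 1: reduction to finite support.}
Let $\psi'$ be as in Lemma~\ref{lem:kernel}(iii). On $x+Q_L$, the function $(\psi-\psi')*\eta$ involves only the values of $\eta$ on $x+Q_{2L}$. By \eqref{eq:mass} and the triangle inequality, its $\|\cdot\|_2$ norm there is at most $\beta\|\psi-\psi'\|_2$. We may therefore assume that $S=\supp\psi$ is finite. Fix $\varepsilon>0$ strictly between the two sides of \eqref{eq:key}.

\smallskip
\textit{Step 2: choice of a window.}
Take $F$ with $|F+S|\le2|F|$, and partition $\R^d$ into half-open cubes $C_j$ of side $2L$. Every point lies in exactly $2^d$ of the sets $C_j+Q_L$, so
\[
\sum_j|(F\cap C_j)+S|\le2^d|F+S|\le2^{d+1}\sum_j|F\cap C_j|.
\]
Hence some non-empty $A_0=F\cap C_j$ satisfies $|A_0+S|\le2^{d+1}|A_0|$. After a translation, $A_0\subset Q_L$. Put $A=A_0+S$ and $n=|A|$, so that $A_0\subset A\subset Q_{2L}$.

Consider all the row vectors $(\eta(x-a))_{a\in A}\in\Z^A$, with $\eta\in\cX$ and $x\in\R^d$. If they do not span $\mathbb Q^A$, a non-zero integer vector orthogonal to them is a common annihilator. Suppose instead that they span, and let $M$ be an $n\times n$ matrix formed by $n$ independent rows. Then
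\begin{equation}\label{eq:M}
|\det M|\ge1,\qquad\|M\|_{\rm HS}^2\le n\beta^2,
\end{equation}
where $\|\cdot\|_{\rm HS}$ is the Hilbert--Schmidt norm and the second bound comes from \eqref{eq:mass}.

\smallskip
\textit{Step 3: $M$ is small on a large subspace.}
Let $\Psi$ be the $A\times A_0$ matrix with entries $\psi(a-b)$. For $b\in A_0$ we have $b+S\subset A$, and so
\[
\sum_{a\in A}\eta(x-a)\psi(a-b)=(\psi*\eta)(x-b).
\]
The choice of $\varepsilon$ now gives $\|M\Psi\|_{\rm HS}^2\le n\varepsilon^2$.

The $A_0\times A_0$ block of $\Psi$ has eigenvalues in $[0,1]$ and trace at least $\rho|A_0|$. Thus at least $\rho|A_0|/2$ of these eigenvalues are at least $\rho/2$. It follows that $\Psi$ has $k\ge\tau n$ singular values $s_i\ge\rho/2$, where $\tau=\rho/2^{d+2}$. Write $\Psi v_i=s_iu_i$ for $i\le k$, with the $v_i$ orthonormal and the $u_i$ orthonormal. With $t=4\varepsilon^2/\rho^2$, we obtain
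\begin{equation}\label{eq:small}
\sum_{i\le k}\|Mu_i\|_2^2\le\frac4{\rho^2}\|M\Psi\|_{\rm HS}^2\le nt .
\end{equation}

\smallskip
\textit{Step 4: the determinant.}
Complete $u_1,\dots,u_k$ to an orthonormal basis of $\C^A$. By Hadamard's inequality, the inequality of the arithmetic and geometric means, \eqref{eq:M} and \eqref{eq:small},
\[
1\le|\det M|^2\le t^k\prod_{i\le k}\frac{\|Mu_i\|_2^2}{t}\prod_{i>k}\|Mu_i\|_2^2\le t^k(1+\beta^2)^n .
\]
On the other hand, the choice of $\varepsilon$ gives $t<(2\beta^2)^{-1/\tau}<1$. Hence $t^k\le t^{\tau n}<(2\beta^2)^{-n}$, a contradiction.
\end{proof}

The next two propositions construct the kernel under hypotheses (i) and (ii), respectively.

\begin{proposition}\label{prop:tiling}
Let $f\in L^1(\R^d)$ be non-zero and compactly supported. If $f*\eta$ is constant almost everywhere for each $\eta\in\cX$, then the members of $\cX$ have a common annihilator.
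\end{proposition}

\begin{proof}
Fix $h\neq0$ and put $g=f-f(\cdot-h)$. Then $g\ne0$, and $g*\eta=0$ for all $\eta\in\cX$. Choose $s$ with $\supp g\subset Q_s$. Then choose an integer $L>2s$ so large that the shell $E=Q_L\setminus Q_{L-2s}$ satisfies $\vol(E)<\frac14\vol(Q_L)$.

\smallskip
\textit{Step 1: the shell determines the cube.}
We claim that if $u$ is a finite linear combination of translates of members of $\cX$ and $u=0$ on $E$, then $u=0$ on $Q_L$. The restriction $u_0=u1_{Q_L}$ is finitely supported in $Q_{L-2s}$. The function $g*u_0$ vanishes outside $Q_{L-s}$, and on $Q_{L-s}$ it equals $g*u=0$. So the product of the entire functions $\widehat g$ and $\widehat{u_0}$ is zero, and $u_0=0$.

\smallskip
\textit{Step 2: many local annihilators.}
Fix a finite subfamily $\cY\subset\cX$ and $n\in\mathbb N$. In this step a \emph{row} is a function
\[
Q_L\ni a\longmapsto\eta(x-a),\qquad\eta\in\cY,\quad x\in Q_{n+L}.
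\]
Let $S$ be the finite set consisting of $0$ and all differences of two points of $\supp\eta\cap Q_{n+2L}$, for $\eta\in\cY$. Any two points in the support of a row differ by an element of $S$.

Take $F$ with $|F+S|\le2|F|$. By \eqref{eq:average} and the choice of $L$, there is $t\in\R^d$ such that the sets
\[
A=(F+t)\cap Q_L,\qquad A'=(F+S+t)\cap E
\]
satisfy $|A'|<|A|/2$. Let $V$ be the real span of the rows that do not vanish identically on $A$. Every element of $V$ is supported in $F+S+t$. By Step~1 and the symmetry of $Q_L$ and $E$, it is therefore determined by its values on $A'$. Thus $\dim V<|A|/2$. Consequently the space
\[
W=\{w\in\R^A:\ w*\eta=0\text{ on }Q_{n+L}\text{ for all }\eta\in\cY\}
\]
has dimension greater than $|A|/2$.

\smallskip
\textit{Step 3: averaging into a kernel.}
Let $P(b,a)$ be the matrix of the orthogonal projection onto $W$, extended by zero outside $A\times A$. Define
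\[
\psi_{\cY,n}(h)=\frac1{|A|}\sum_{a\in A}P(a+h,a).
\]
This function is supported in $Q_{2L}$, and $\psi_{\cY,n}(0)=\dim W/|A|>1/2$. Each column $P(\cdot,a)$ belongs to $W$. So for $\eta\in\cY$ and $x\in Q_n$,
\[
(\psi_{\cY,n}*\eta)(x)=\frac1{|A|}\sum_{a\in A}\bigl(P(\cdot,a)*\eta\bigr)(x+a)=0 .
\]
For finitely supported $u\colon\R^d\to\C$, put $u_c=u(c+\cdot)|_A$. Then
\[
\sum_{y,z}\psi_{\cY,n}(y-z)\overline{u(y)}u(z)=\frac1{|A|}\sum_{c\in\R^d}\langle Pu_c,u_c\rangle .
\]
The right side lies between $0$ and $|A|^{-1}\sum_c\|u_c\|_2^2=\|u\|_2^2$. Hence $\psi_{\cY,n}$ is a kernel.

\smallskip
\textit{Step 4: passage to the limit.}
Kernels are bounded by $1$. By Tychonoff's theorem, the net $(\psi_{\cY,n})$, directed by increasing $\cY$ and $n$, has a pointwise cluster point $\psi$. It is a kernel supported in $Q_{2L}$, with $\psi(0)\ge1/2$. Each equation $(\psi*\eta)(x)=0$ involves only finitely many values of $\psi$, so it passes to the limit. Thus $\psi*\eta=0$ for all $\eta\in\cX$, and Proposition~\ref{prop:key} applies with $2L$ in place of $L$.
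\end{proof}

\begin{proposition}\label{prop:gaps}
If the spectra of all members of $\cX$ lie in one lacunary set $\Sigma$, then the members of $\cX$ have a common annihilator.
\end{proposition}

\begin{proof}
Choose $\delta,\rho>0$ and balls $U_n$, with radii tending to infinity, in each of which $\Xi=\{\xi:\dist(\xi,\Sigma)\ge\delta\}$ occupies a proportion at least $\rho$. Below, $k$ is an arbitrary positive integer. Implied constants may depend on $k,d,D,\delta$ and on fixed cut-off functions, but not on $L$, $x$, $\xi$ or $\eta\in\cX$.

\smallskip
\textit{Step 1: averaging over the gaps.}
For a bounded measurable function $G$, let $\mathcal M(G)$ be the Banach limit of its averages over the balls $U_n$. For finitely supported $v$ we have $\mathcal M(|\widehat v|^2)=\|v\|_2^2$, because non-trivial characters have mean zero. Define
\[
\mu(h)=\mathcal M\bigl(\xi\mapsto1_\Xi(\xi)e(\xi\cdot h)\bigr).
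\]
For finitely supported $u$ and $v$,
\[
\sum_y\overline{v(y)}\,(\mu*u)(y)=\mathcal M\bigl(1_\Xi\,\widehat u\,\overline{\widehat v}\bigr).
\]
Taking $u=v$ shows that $\mu$ is a kernel, and $\mu(0)\ge\rho$. The Cauchy--Schwarz inequality gives $\|\mu*u\|_2\le\sup_\Xi|\widehat u|$. Writing $\mu_\zeta(h)=e(\zeta\cdot h)\mu(h)$ and modulating $u$, we get
\begin{equation}\label{eq:bessel}
\|\mu_\zeta*u\|_2\le\sup_{\xi\in\Xi}|\widehat u(\xi+\zeta)|\qquad(\zeta\in\R^d).
\end{equation}

\smallskip
\textit{Step 2: truncating $\eta$.}
Fix a smooth $\theta\colon\R^d\to[0,1]$, supported in $Q_3$ and equal to $1$ on $Q_2$. Put $\theta_L=\theta(\cdot/L)$. For $\eta\in\cX$ and $x\in\R^d$, let $u=\theta_L(\cdot-x)\,\eta$. We claim that
\begin{equation}\label{eq:decay}
|\widehat u(\xi)|=O(L^{-k})\qquad\text{whenever }\dist(\xi,\Sigma)\ge\delta/2 .
\end{equation}

Fix a smooth $\chi$, supported in $B_{\delta/4}$ and equal to $1$ near $0$. Write $\theta_L=\theta'+\theta''$ with $\widehat{\theta'}=\chi\,\widehat{\theta_L}$. The contribution of $\theta'$ to $\widehat u(\xi)$ is $\sum_y\eta(y)\theta'(y-x)e(-\xi\cdot y)$. This is the value of $\widehat\eta$ on a test function supported in $B(\xi,\delta/4)$, so it is zero.

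Every Schwartz seminorm of $\widehat{\theta''}(\omega)=(1-\chi(\omega))L^d\widehat\theta(L\omega)$ is $O(L^{-k})$. Therefore $|\theta''(y)|=O\bigl(L^{-k}(1+|y|)^{-d-1}\bigr)$. Summing against $|\eta|$ proves \eqref{eq:decay}.

\smallskip
\textit{Step 3: truncating $\mu$.}
Fix a smooth $\phi$ supported in $Q_1$, with $\widehat\phi\ge0$ and $\phi(0)=\int\widehat\phi=1$. By Lemma~\ref{lem:kernel}(ii),
\[
\psi=\phi(\cdot/L)\,\mu=\int\widehat\phi(\zeta)\,\mu_{\zeta/L}\,d\zeta
\]
is a kernel supported in $Q_L$, with $\psi(0)\ge\rho$. On $x+Q_L$ we have $\psi*\eta=\psi*u$. Minkowski's inequality and \eqref{eq:bessel} give
\[
\bigl\|(\psi*\eta)1_{x+Q_L}\bigr\|_2\le\int\widehat\phi(\zeta)\,\sup_{\xi\in\Xi}|\widehat u(\xi+\zeta/L)|\,d\zeta .
\]
The range $|\zeta|\le\delta L/2$ contributes $O(L^{-k})$, by \eqref{eq:decay}. So does the remaining range, since $|\widehat u|\le(6L)^dD$ and $\widehat\phi$ decays rapidly.

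Thus the left side of \eqref{eq:key} tends to zero faster than any power of $L$. The right side is a constant times a fixed power of $L$. Proposition~\ref{prop:key} therefore applies when $L$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
Propositions~\ref{prop:tiling} and~\ref{prop:gaps} give (i)$\Rightarrow$(iii) and (ii)$\Rightarrow$(iii), and Lemma~\ref{lem:dilation} gives (iii)$\Rightarrow$(iv). For the uniformity, apply the propositions to the family of \emph{all} configurations with $\|\eta\|\le D$ that satisfy (i) for the given $f$, or that have spectrum in the given lacunary set.

Now assume (iv). Let $\nu=(\delta_{h_1}-\delta_0)*\cdots*(\delta_{h_m}-\delta_0)$. Then $\nu*\eta=0$, and the function $f=\nu*1_{B_1}$ is non-zero because its Fourier transform is a product of non-zero entire functions. This proves (i). Moreover, the spectrum of $\eta$ lies in $\bigcup_i\{\xi:\xi\cdot h_i\in\Z\}$. The $\delta$-neighbourhood of this set has upper density at most $2\delta\sum_i|h_i|$, which is less than $1$ for small $\delta$. This proves (ii).
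\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:tiling} and~\ref{cor:szego}]
If $\Lambda$ is as in Corollary~\ref{cor:tiling}, comparing volumes shows that a unit cube contains at most $w\vol([0,1]^d+\overline\Omega)/\vol(\Omega)$ points of $\Lambda$. So the theorem applies with $f=1_\Omega$ and a density bound independent of $\Lambda$.

In Corollary~\ref{cor:szego}, extend $\eta$ by zero to $\R^d$. Its spectrum is $\Z^d$-invariant and misses a ball, so it is lacunary. Restrict an annihilator to a coset of $\Z^d$ that meets its support, and translate it into $\Z^d$. The result is again an annihilator, and Lemma~\ref{lem:dilation} gives the decomposition on $\Z^d$.
\end{proof}

\section{Proof of the periodicity theorem}\label{sec:main}

Let $\eta$ be as in Theorem~\ref{thm:main}, with support $\Lambda$. The Voronoi cell of a point $y\in\Lambda$ lies in $B(y,R)$ and is determined by $\Lambda\cap B(y,2R)$. Points with adjacent cells are at most $2R$ apart, so $r\le2R$.

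For part (a), Kari and Szabados's count of equations and unknowns cannot be made on a lattice window. We make it on a translate of a set satisfying \eqref{eq:folner}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $\pi_1,\dots,\pi_N\colon B_T\to\Z$ be the patches of radius $T$, where $N=N_\eta(T)$. Let $V_i\subset B_R$ be the Voronoi cell of the origin in $\pi_i$, and put $S=\bigcup_i\supp\pi_i$.

Every $x\in\R^d$ can be written as $y+s$, where $y\in\Lambda$ has some patch $\pi_i$ and $s\in V_i$. Then $\eta(x-a)=\pi_i(s-a)$ for all $a\in B_{T-R}$. Thus a non-zero integer vector $\nu$ on a finite set $A\subset B_{T-R}$ is an annihilator provided that
\begin{equation}\label{eq:system}
\sum_{a\in A}\nu(a)\,\pi_i(s-a)=0\qquad(1\le i\le N,\ s\in V_i).
\end{equation}

By the hypothesis and \eqref{eq:folner}, there is a finite $F$ with $|F+S|\,Nv<|F|\vol(B_{T-R})$. By \eqref{eq:average}, some $t\in\R^d$ satisfies
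\[
\sum_{i=1}^N|(F+S+t)\cap V_i|<|(F+t)\cap B_{T-R}|.
\]
Take $A=(F+t)\cap B_{T-R}$. An equation in \eqref{eq:system} is trivial unless $s\in F+S+t$. The system therefore has fewer non-trivial equations than unknowns, and so has a non-zero integer solution.
\end{proof}

For part (b) we find local periods by the pigeonhole principle and then join them together. This is the strategy used on $\Z^2$ in \cite{EKM,QZ}. Put
\[
\ell=\frac{T}{10(d+1)},\qquad u=(d+1)\ell=\frac T{10}.
\]
A vector $g$ is a \emph{short period on} a set $U$ if $|g|\le\ell$ and $\eta(x+g)=\eta(x-g)=\eta(x)$ for all $x\in U$. Let $\Per(z,s)$ be the set of short periods on $B(z,s)$. Note that a lattice generated by independent vectors of length at most $\ell$ comes within $d\ell$ of every point of its span.

\begin{lemma}\label{lem:local}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item Let $g$ be an integer combination of $g_1,\dots,g_k\in\Per(z,s)$. If $x$ and $x+g$ lie in $B(z,s-k\ell)$, then $\eta(x+g)=\eta(x)$.
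\item Let $s\ge2u$, and let $H$ be a subspace spanned by elements of $\Per(z,s)$. Every short period on $(z+H)\cap B(z,d\ell)$ is a short period on $(z+H)\cap B(z,s-u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $g=\sum n_ig_i$. As $t$ increases from $0$ to $1$, round each coefficient $tn_i$ towards zero, changing one coefficient at a time. This gives a path from $x$ to $x+g$ with steps $\pm g_i$. It stays within $k\ell$ of the segment $[x,x+g]$, and hence inside $B(z,s)$. No step changes the value of $\eta$.

(ii) Let $g$ be the given period and let $x\in(z+H)\cap B(z,s-u)$. Choose a basis of $H$ in $\Per(z,s)$, and an integer combination $h$ of it with $x+h\in B(z,d\ell)$. The points $x$, $x\pm g$, $x+h$ and $x+h\pm g$ all lie in $B(z,s-d\ell)$. By (i),
\[
\eta(x\pm g)=\eta(x+h\pm g)=\eta(x+h)=\eta(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
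The hypothesis can be written as
\begin{equation}\label{eq:hyp}
N_\eta(T)<\Bigl(\frac{\ell}{4R}\Bigr)^d\Bigl(\frac r{2\ell}\Bigr)^{d-2}.
\end{equation}
Since $N_\eta(T)\ge1$ and $r\le2R$, it forces $\ell>2^dR\ge4R$.

\smallskip
\textit{Step 1: for every $z$, the span of $\Per(z,9u)$ has dimension at least $d-1$.}
The balls of radius $R$ centred at the points of $\Lambda\cap B(z,\ell/2)$ cover $B(z,\ell/4)$. So there are at least $(\ell/4R)^d$ such points. If two of them have the same patch of radius $T$, their difference belongs to $\Per(z,9u)$.

Suppose the span had dimension at most $d-2$. The points with a given patch would then lie in an affine subspace of dimension $d-2$. Being $r$-separated, they would number at most $(1+\ell/r)^{d-2}\le(2\ell/r)^{d-2}$. This contradicts \eqref{eq:hyp}.

\smallskip
Call $z\in\R^d$ \emph{regular} if $\Per(z,4u)$ spans $\R^d$, and \emph{singular} otherwise. By Step~1, at a singular point $z$ the sets $\Per(z,4u)$ and $\Per(z,9u)$ span the same hyperplane $H_z$.

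\smallskip
\textit{Step 2: periods pass through regular points.}
Suppose $z'$ is regular and $|z'-z|\le u$. Lemma~\ref{lem:local}(ii), applied at $z'$ with $H=\R^d$ and $s=4u$, gives
\begin{equation}\label{eq:pass}
\Per(z,3u)\subset\Per(z',3u).
\end{equation}
If every point is regular, all elements of $\Per(0,3u)$ are therefore global periods, and we are done. Assume from now on that singular points exist.

\smallskip
\textit{Step 3: the hyperplane $H_z$ is the same for all singular $z$.}
Let $z$ be singular, and choose a basis of $H_z$ in $\Per(z,9u)$. If $h$ is an integer combination of this basis with $|h|\le3u$, then $\eta(\cdot+h)=\eta$ on $B(z,5u)$, by Lemma~\ref{lem:local}(i). Hence $\Per(z+h,4u)=\Per(z,4u)$. So $z+h$ is singular, with $H_{z+h}=H_z$.

Let $w\in z+H_z$ with $|w-z|\ge2u$. We can choose $h$ so that $z+h$ is within $u$ of the point of $[z,w]$ at distance $2u$ from $z$. Then $|w-(z+h)|\le|w-z|-u$. Repeating this, we find that every point of $z+H_z$ is within $2u$ of a singular point with the same hyperplane.

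Suppose now that two singular points $z_1,z_2$ have different hyperplanes. Then $z_1+H_{z_1}$ and $z_2+H_{z_2}$ intersect. By the preceding paragraph we may assume that $|z_1-z_2|\le4u$. But then $\Per(z_2,9u)\subset\Per(z_1,4u)$, so $H_{z_2}\subset H_{z_1}$, a contradiction. Denote the common hyperplane by $H$.

\smallskip
\textit{Step 4: for every $z$, the set $\Per(z,3u)$ contains a basis of $H$.}
This is clear if $z$ is singular. Otherwise join a singular point to $z$ by a chain with steps of length at most $u$. Then apply \eqref{eq:pass} along the chain, starting from its last singular point.

Fix such a basis for each $z$, and let $\Gamma_z\subset H$ be the lattice it generates.

\smallskip
\textit{Step 5: the intersection $\Gamma=\bigcap_z\Gamma_z$ has rank $d-1$.}
Every element of $\Per(z,3u)$ has length at most $\ell\le T$ and is a difference of two points of $\Lambda$. There are finitely many such vectors, because $N_\eta(T)<\infty$. Hence only finitely many lattices $\Gamma_z$ occur. It suffices to show that $\Gamma_z$ and $\Gamma_{z'}$ are commensurable when $|z-z'|\le\ell$.

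The $2d-2$ chosen generators of these two lattices all lie in $\Per(z,3u-\ell)$. Take $x\in\Lambda\cap B(z,R)$, and let $g\in\Gamma_z+\Gamma_{z'}$ with $|g|<r$. Lemma~\ref{lem:local}(i) gives $x+g\in\Lambda$, so $g=0$. Thus $\Gamma_z+\Gamma_{z'}$ is a discrete subgroup of $H$, and both lattices have finite index in it.

\smallskip
\textit{Step 6: the elements of $\Gamma$ are periods.}
Fix $x\in\R^d$ and one of the chosen generators $g$ of $\Gamma_x$. It is a short period on $(x+H)\cap B(x,2u)$. Suppose it is a short period on $(x+H)\cap B(z,2u)$ for some $z\in x+H$, and let $z'\in x+H$ satisfy $|z'-z|\le u$. By Step~4 and Lemma~\ref{lem:local}(ii), with $s=3u$, it is then a short period on $(x+H)\cap B(z',2u)$.

Hence $g$ is a short period on all of $x+H$. The restriction of $\eta$ to $x+H$ is therefore invariant under $\Gamma_x$, which contains $\Gamma$. As $x$ was arbitrary, $\eta$ is invariant under $\Gamma$.
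\end{proof}

It remains to treat $j\le d-2$. The phenomenon is the one found by Cassaigne \cite{Cas}. We give an explicit example, so that the proof of Corollary~\ref{cor:LP} is complete.

\begin{proposition}\label{prop:example}
For every $d\ge3$ there is a Delone set $\Lambda\subset\R^d$ with no non-zero period and with $N_\Lambda(T)=O(T^2\log^{d-1}T)$.
\end{proposition}

\begin{proof}
Choose powers of two $2\le p_1<q_1<p_2<q_2<\cdots$ with $q_k\ge2^{p_k}$. Let the sequence $i(k)$ take each value in $\{2,\dots,d\}$ infinitely often. Put
\[
A_k=\{x\in\Z^d:\ x_1\equiv q_k/2\ (\mathrm{mod}\ q_k),\ \ x_{i(k)}\equiv0\ (\mathrm{mod}\ p_k)\},
\]
and let $A=\bigcup_kA_k$. Distinct sets $A_k$ occupy distinct hyperplanes $x_1=\text{const}$, in which they have distinct densities. A period $h$ of $A$ must therefore preserve every $A_k$. Then $q_k\mid h_1$ and $p_k\mid h_{i(k)}$ for all $k$, so $h=0$.

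We count the patterns of $A$ in lattice cubes of side $n$, where $q_k/2\le n<q_{k+1}/2$. The set $A_1\cup\dots\cup A_k$ has period $q_k$ in the first coordinate and period $p_k$ in each of the others. So the cubes that meet no later $A_j$ show at most $q_kp_k^{d-1}\le2np_k^{d-1}$ patterns.

Any other cube meets the later sets in a single hyperplane $x_1=\text{const}$, belonging to one $A_j$ with $j>k$. Its pattern is determined by the following data:
\begin{itemize}
\item the position of that hyperplane in the cube, which also fixes the first coordinate of the cube modulo $q_k$;
\item the other coordinates of the cube modulo $p_k$;
\item the index $i(j)$;
\item the non-empty trace of $p_j\Z$ on an interval of $n$ integers.
\end{itemize}
The trace has at most $n$ possibilities for $j=k+1$, and is a single point for $j>k+1$. This gives at most $2dn^2p_k^{d-1}$ patterns, and $p_k\le\log_2(2n)$.

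Finally, let $\Lambda=\Z^d\cup(A+(\frac13,0,\dots,0))$. It satisfies the stated complexity bound. A period of $\Lambda$ must preserve $\Z^d$, the only coset of $\Z^d$ contained in $\Lambda$, and so is a period of $A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LP}]
The case $j=d$ is proved in \cite{LP}, and the case $j=d-1$ follows from Theorem~\ref{thm:main}(b). If $j\le d-2$, then $d-j+1\ge3$. The set in Proposition~\ref{prop:example} then satisfies the hypothes of the conjecture for every choice of $c_j>0$, and has no non-zero period.
\end{proof}

We close with the limits of these results. The constant $\kappa$ is far from optimal, and Theorem~\ref{thm:main}(b) does not improve the known constants in Nivat's conjecture on $\Z^2$. Also, we do not know whether a single spectral gap can replace condition (ii) of Theorem~\ref{thm:decomp} for Delone sets of finite local complexity, as it does on the lattice by Corollary~\ref{cor:szego}.

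\begin{thebibliography}{99}

\bibitem{Bha} S.~Bhattacharya, \emph{Periodicity and decidability of tilings of $\Z^2$}, Amer. J. Math. \textbf{142} (2020), 255--266.

\bibitem{BSW} A.~Borichev, M.~Sodin and B.~Weiss, \emph{Spectra of stationary processes on $\Z$}, in: 50 Years with Hardy Spaces, Birkh\"auser, 2018.

\bibitem{Cas} J.~Cassaigne, \emph{Subword complexity and periodicity in two or more dimensions}, in: Developments in Language Theory (Aachen, 1999), World Scientific, 2000.

\bibitem{CG} C.~F.~Colle and E.~Garibaldi, \emph{A modular structure theorem for minimal periodic decompositions and periodicity of configurations with $P_\eta(4,n)\le4n$}, arXiv:2606.10193.

\bibitem{CK15} V.~Cyr and B.~Kra, \emph{Nonexpansive $\Z^2$-subdynamics and Nivat's conjecture}, Trans. Amer. Math. Soc. \textbf{367} (2015), 6487--6537.

\bibitem{CK16} V.~Cyr and B.~Kra, \emph{Complexity of short rectangles and periodicity}, European J. Combin. \textbf{52} (2016), 146--173.

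\bibitem{DGGM1} J.~de Dios Pont, J.~Greb\'ik, R.~Greenfeld and J.~Madrid, \emph{Periodicity and decidability of translational tilings by rational polygonal sets}, arXiv:2408.02151.

\bibitem{DGGM2} J.~de Dios Pont, J.~Greb\'ik, R.~Greenfeld and J.~Madrid, \emph{Translational tilings by axis-parallel polygonal sets}, arXiv:2610.15785.

\bibitem{EKM} C.~Epifanio, M.~Koskas and F.~Mignosi, \emph{On a conjecture on bidimensional words}, Theoret. Comput. Sci. \textbf{299} (2003), 123--150.

\bibitem{Gre} R.~Greenfeld, \emph{Translational tilings: structured or wild?}, arXiv:2509.25576.

\bibitem{GT} R.~Greenfeld and T.~Tao, \emph{The structure of translational tilings in $\Z^d$}, Discrete Anal. (2021), Paper No.~16.

\bibitem{HK} P.~Herva and J.~Kari, \emph{Periodicity and local complexity of Delone sets}, preprint, 2025.

\bibitem{Jul} A.~Julien, \emph{Complexity as a homeomorphism invariant for tiling spaces}, Ann. Inst. Fourier \textbf{67} (2017), 539--577.

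\bibitem{KS} J.~Kari and M.~Szabados, \emph{An algebraic geometric approach to Nivat's conjecture}, Inform. and Comput. \textbf{271} (2020), 104481.

\bibitem{Kol} M.~N.~Kolountzakis, \emph{On the structure of multiple translational tilings by polygonal regions}, Discrete Comput. Geom. \textbf{23} (2000), 537--553.

\bibitem{KLa} M.~N.~Kolountzakis and J.~C.~Lagarias, \emph{Structure of tilings of the line by a function}, Duke Math. J. \textbf{82} (1996), 653--678.

\bibitem{KLe} M.~N.~Kolountzakis and N.~Lev, \emph{On non-periodic tilings of the real line by a function}, Int. Math. Res. Not. (2016), 4588--4601.

\bibitem{LP} J.~C.~Lagarias and P.~A.~B.~Pleasants, \emph{Local complexity of Delone sets and crystallinity}, Canad. Math. Bull. \textbf{45} (2002), 634--652.

\bibitem{LM} H.~Leptin and D.~M\"uller, \emph{Uniform partitions of unity on locally compact groups}, Adv. Math. \textbf{90} (1991), 1--14.

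\bibitem{Luck} W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994), 455--481.

\bibitem{OAI} OpenAI, \emph{A translational tile with no fully periodic tiling in dimension three}, preprint, github.com/openai/math, 2026.

\bibitem{QZ} A.~Quas and L.~Zamboni, \emph{Periodicity and local complexity}, Theoret. Comput. Sci. \textbf{319} (2004), 229--240.

\bibitem{Str} E.~J.~Straube, \emph{Power series with integer coefficients in several variables}, Comment. Math. Helv. \textbf{62} (1987), 602--615.

\bibitem{Tse} A.~Tselishchev, \emph{A new example of crystalline-type measure with unit masses and an application to tiling of the real line by translates of a function}, arXiv:2608.09354.

\end{thebibliography}

\end{document}
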